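\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf The Runge--Gross Theorem without Analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Time-dependent density functional theory rests on the claim that the initial state and the one-particle density of a quantum system determine its external potential. The argument of Runge and Gross uses Taylor expansions in time, which miss smoothly switched fields and break down for Coulomb forces. In this article, we start from the force balance equation and identify the potential through its action. A cancellation in the relative energy of two states then removes the loss of derivatives in the inversion. For positive densities, we prove uniqueness and Lipschitz stability with Coulomb interaction and potentials that are only Lipschitz in time. The result holds on the torus, and on the whole space under a condition at infinity that admits unknown moving point nuclei and laser fields. We also prove the classical statement for time-analytic perturbations of molecules. Finally, a ridge estimator of the potential is shown to converge, which establishes local existence of the Kohn--Sham potential for smooth positive densities on the torus.
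\end{abstract}

\section{Introduction}
\subsection{Literature review and motivation}

Time-dependent density functional theory is a standard tool for computing the dynamics of electrons. It replaces a wave function of $3N$ variables by a density of three variables, and two assertions justify this reduction. The first, due to \citet{RG}, is that the density and the initial state determine the external potential up to a function of time. The second, due to \citet{vL99}, is that the density can be reproduced by noninteracting particles in a suitable potential, called the Kohn--Sham potential.

Both arguments compare Taylor coefficients at the initial time, so they say nothing about a field that is switched on smoothly. They are also unsuited to Coulomb forces. Nuclear cusps produce nonanalytic time dependence \citep{YMB}. \citet{FLLS} made the Runge--Gross argument rigorous for smooth potentials and states, and showed that under Coulomb interaction the expansion generally exists only to finite order. Thus the theorem was left unproved for molecules even when the applied field is analytic.

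Taylor expansions have been avoided for linear response around a ground state \citep{vL01}, for pure dipole fields \citep{RPB}, and on finite lattices \citep{FT}. In the continuum, the inversion has been recast as a nonlinear Schr\"odinger equation \citep{MTWB} and as a fixed-point problem \citep{RvL}. The latter relies on a bound for the response of the internal forces that is assumed rather than derived; see the review by \citet{RPvL}. The obstacle is that the potential is recovered from derivatives of the state, so that a direct iteration loses regularity at every step.

A related difficulty arises in statistics when a regression map is a differential operator $\cD$. \citet{LY} identify such an operator by its action on functions. They pass to $\cL^{-1}\circ\cD\circ\mathcal{A}$, where $\mathcal{A}$ and $\cL^{-1}$ are solution operators, and measure errors in a norm induced by the action. They then fit by ridge regression in a reproducing kernel Hilbert space and examine smoothed residuals. Our formulation of the density-to-potential problem resembles their identification, and we adapt their ridge regression to construct the Kohn--Sham potential.

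\subsection{Formulation of the inverse problem and examples}

Let $\Omega$ be $\R^3$ or the torus $\T^3=(\R/\mathbb{Z})^3$. For a function $g$ on $\Omega$, write $g^\sharp=\sum_{j=1}^Ng(x_j)$. The model is
\begin{equation}\label{eq:model}
i\dot\psi=H(t)\psi,\qquad H(t)=-\sum_{j=1}^ND_j^2+U+v(t)^\sharp,\qquad 0\le t\le T,
\end{equation}
where $U=\sum_{j<k}u(x_j-x_k)$ is a known interaction and $D_j=\nabla_j+iA(t)$. The state $\psi(t)$ is a function on $\Omega^N$ with values in a finite-dimensional complex space. No symmetry is imposed, so fermions and bosons with spin are included.

The vector $A(t)\in\R^3$, with $A(0)=0$, represents a uniform electric field. Multiplication of $\psi$ by $\exp\{i(A\cdot x)^\sharp\}$ removes $A$ and replaces $v$ by the total potential
\[ V(t,x)=v(t,x)-\dot A(t)\cdot x . \]
On the torus we take $A=0$. The density is $\rho=\sum_jM_j|\psi|^2$, where $M_j$ integrates out all variables except $x_j$. The problem is to recover $V$ from $\psi(0)$ and $\rho$. The following cases are typical.
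\begin{enumerate}
\item \emph{Molecule in a laser pulse}. Here $\Omega=\R^3$, $u=|x|^{-1}$ and $v=-\sum_lZ_l|x-R_l|^{-1}$. The field $\dot A$ has finite duration and need not be analytic.
\item \emph{Moving nuclei}. In a collision the positions $R_l(t)$ vary, so the singularities of $v$ are themselves unknown.
\item \emph{Periodic cell}. Here $\Omega=\T^3$, $u$ is the periodic Coulomb potential, and $v$ has no prescribed spatial form.
\end{enumerate}

\subsection{Our contributions}

First, we prove the Runge--Gross theorem without analyticity and with Coulomb singularities (Theorem~\ref{thm:RG}), as a consequence of a Lipschitz stability estimate (Theorem~\ref{thm:stab}). On $\R^3$, the only smoothness required of the initial state is that it lies in the domain of the Hamiltonian. Second, we obtain the classical statement for bound states of molecules, where the obstruction of \citet{FLLS} applies (Corollary~\ref{cor:mol}). Third, we construct the Kohn--Sham potential for smooth densities by a regularized procedure with an error bound (Theorem~\ref{thm:KS}), and apply it to Coulomb-interacting electrons (Corollary~\ref{cor:KS}). To our knowledge these results are new, although the density functional literature is cited from memory.

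The results have limits. Outside the analytic case we assume a positive density, and on $\R^3$ we do not treat differences of potentials that enter from spatial infinity (Assumption~\ref{asm:tail}). The existence theorem is local in time and is proved on the torus.

Section~\ref{sec:method} describes the method, Section~\ref{sec:theory} states the theorems, and Section~\ref{sec:app} applies them to Coulomb systems. The proofs are given in the Supplementary Material that follows.

\section{Proposed Methodology}\label{sec:method}
\subsection{Action-aware identification of the potential}

Take the state as predictor and $F=\ddot\rho+\Delta^2\rho$ as response. The force balance equation, which also underlies the earlier work, is the differential regression
\begin{equation}\label{eq:reg}
F=\cD(\psi)-\cL_\rho V .
\end{equation}
Neither $V$ nor $\psi$ is smooth, so both operators are defined by their action on real test functions $f\in C_c^\infty(\Omega)$:
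\begin{align*}
\langle\cL_\rho V,f\rangle&=-2\int_\Omega V\Div(\rho\nabla f),\\
\langle\cD(\psi),f\rangle&=4\sum_j\langle D_j\psi,\operatorname{Hess}f(x_j)D_j\psi\rangle-2\int_{\Omega^N}|\psi|^2\,\nabla f^\sharp\cdot\nabla U .
\end{align*}
If $\mathcal{A}:V\mapsto\psi$ is the solution operator of \eqref{eq:model}, then formally
\[ V=\cL_\rho^{-1}\circ\cD\circ\mathcal{A}(V)-\cL_\rho^{-1}F . \]
This composition has the form used by \citet{LY}, and it is essentially the fixed-point map of \citet{RvL}. We do not try to prove that it contracts. We measure a difference $h$ of potentials by its action, through $\|\cL_\rho h\|_-$, where
\[ \|g\|_-=\sup\{|\langle g,f\rangle|:f\in C_c^\infty(\Omega),\ \|f\|_{W^{2,3}}\le1\} \]
is the norm of $W^{-2,3/2}$. In this weak norm, $\cD$ is Lipschitz for the $H^1$ distance between states, despite the Coulomb singularity.

It remains to control that distance without differentiating $h$. The leading contribution of $h$ to the energy of $\psi_2-\psi_1$ turns out to be $-\int h(\dot\rho_2-\dot\rho_1)$, which vanishes when the densities agree. This is identity \eqref{eq:key} below, and it is the main new step. The comparison follows the relative energy method of \citet{Daf}, with the potential in the role of the pressure of an incompressible fluid, as in \citet{CKPSW}.

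\subsection{Regularized estimation and smoothed residuals}

Suppose now that $\rho$ is prescribed on $\T^3$. We seek a potential under which a vector of orbitals $\Phi(t):\T^3\to\mathbb{C}^m$, starting from $\Phi_0$, has $|\Phi|^2=\rho$. This is \eqref{eq:model} with $N=1$, and $\cD(\Phi)=4\sum_{a,b}\partial_a\partial_b\Re(\partial_a\bar\Phi\cdot\partial_b\Phi)$.

Let $\mathcal{H}$ be the reproducing kernel Hilbert space of real mean-zero $H^2$ functions, with norm $\|\Delta v\|_{L^2}$. At each time, put $r=|\Phi|^2$ and fit \eqref{eq:reg} by
\[ \hat v_\lambda=\operatorname*{arg\,min}_{v\in\mathcal{H}}\Big\{\|\cL_r^{-1/2}(F-\cD(\Phi)+\cL_rv)\|_{L^2}^2+\lambda\|v\|_{\mathcal{H}}^2\Big\}. \]
The fitted potential drives the orbitals, which gives the closed system
\begin{equation}\label{eq:ridge}
i\dot\Phi=(-\Delta+\hat v_\lambda)\Phi,\qquad(\cL_r+\lambda\Delta^2)\hat v_\lambda=\cD(\Phi)-F,\qquad\Phi(0)=\Phi_0 .
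\end{equation}
By \eqref{eq:reg} for $\Phi$, the mean-zero residual $\eps=r-\rho$ satisfies
\begin{equation}\label{eq:resid}
\ddot\eps+\Delta^2\eps=\lambda\Delta^2\hat v_\lambda .
\end{equation}
We measure the lack of fit by the smoothed residual $Q(\eps)=\|\Delta^{-1}\dot\eps\|_{L^2}^2+\|\eps\|_{L^2}^2$. The derivative of $Q(\eps)/(2\lambda)$ is $\int\hat v_\lambda\dot\eps$. Adding this quantity to the energy therefore preserves the cancellation for every $\lambda>0$.

\section{Theoretical Guarantees}\label{sec:theory}

An unmarked norm is the $L^2$ norm, inner products are antilinear in the first argument, and $L^{p,q}$ denotes a Lorentz space. We write $\lesssim$ for inequality up to a constant and $\asymp$ when it holds both ways. Put
\[ [\psi]_p=\max_j\|(M_j|\psi|^2)^{1/2}\|_{L^p(\Omega)},\qquad\|w\|_*=\|w\|_{L^{3/2}+L^\infty}. \]
Let $\cV$ consist of the real functions $h=E\cdot x+w$ with $E\in\R^3$ and $\|w\|_*<\infty$, where $E=0$ on the torus. For a bounded set $B$, define
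\[ \|h\|_{\cV}=|E|+\inf_{c\in\R}\|w-c\|_*,\qquad\|h\|_B=\inf_{c\in\R}\|h-c\|_{L^{3/2}(B)} . \]
Two systems under comparison carry subscripts $1,2$ and have the same $N$ and $u$. We always write $h=V_2-V_1$.

\begin{assumption}\label{asm:pot}
The interaction $u$ is real, even and $C^1$ away from the origin, with $|u|\lesssim1+|x|^{-1}$ and $|\nabla u|\lesssim1+|x|^{-2}$. The real potential $t\mapsto v(t)$ is bounded into $L^{3,\infty}+L^\infty$ and Lipschitz into $L^{3/2,\infty}+L^\infty$. The function $A$ is Lipschitz.
\end{assumption}

\begin{assumption}\label{asm:state}
The solution $t\mapsto\psi(t)$ is bounded into $H^2$ and Lipschitz into $L^2$, and $\int_0^T[\dot\psi]_6^2\,dt<\infty$.
\end{assumption}

\begin{assumption}\label{asm:tail}
There are a bounded open set $B$ and a constant $C_0$ such that $\|h(t)\|_{\cV}\le C_0\|h(t)\|_B$ for almost every $t$.
\end{assumption}

Assumption~\ref{asm:pot} admits point nuclei on Lipschitz paths, because
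\[ \big||x-a|^{-1}-|x-b|^{-1}\big|\le\tfrac12|a-b|\,(|x-a|^{-2}+|x-b|^{-2}). \]
Assumption~\ref{asm:state} is verified in Proposition~\ref{prop:regular}. Assumption~\ref{asm:tail} always holds on the torus, with $B=\T^3$. On $\R^3$ it holds in the following cases.

\begin{example}\label{ex:tail}
Suppose the external charges of the two systems agree outside a ball, so that $h(t)$ is harmonic for $|x|>R$. Then $h=E\cdot x+c+h_0$ with $h_0\to0$ at infinity. Take $B=\{|x|<2R\}$. On $R<|x|<2R$, the spherical harmonic components of degrees zero and one have the radial profiles $1,|x|^{-1}$ and $|x|,|x|^{-2}$. Projecting onto them gives $|E|+|c-c'|\lesssim\|h-c'\|_{L^{3/2}(B)}$ for every $c'$. Hence $|E|+\|h_0\|_{L^{3/2}(B)}\lesssim\|h\|_B$. The mean value property and the maximum principle give the same bound for $\sup_{|x|\ge3R/2}|h_0|$, and Assumption~\ref{asm:tail} follows.

It also holds if $h(t)$ stays in a finite-dimensional subspace of $\cV$, since the two seminorms have the same null space there once $B$ is large.
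\end{example}

\subsection{Regularity and coercivity}

The first proposition supplies the states. Its proof on $\R^3$ uses Strichartz estimates in the manner of \citet{Yaj}.

\begin{proposition}\label{prop:regular}
Let Assumption~\ref{asm:pot} hold and $\psi(0)\in H^2$. If $\Omega=\T^3$, suppose also that $\dot v\in L^\infty(0,T;H^1)$ and $H(0)\psi(0)\in H^1$. Then \eqref{eq:model} has a unique solution satisfying Assumption~\ref{asm:state}.
\end{proposition}

The density of such a solution is continuous, so pointwise positivity is meaningful. The next two propositions treat the two operators in \eqref{eq:reg}.

\begin{proposition}\label{prop:force}
Under Assumptions~\ref{asm:pot}--\ref{asm:state}, equation \eqref{eq:reg} holds for almost every $t$. For two such systems, with $\cD_k$ formed from $A_k$,
\[ \|\cD_2(\psi_2)-\cD_1(\psi_1)\|_-\lesssim\|\psi_2-\psi_1\|_{H^1}+|A_2-A_1| . \]
\end{proposition}

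\begin{proposition}\label{prop:coer}
Let two systems satisfy Assumptions~\ref{asm:pot}--\ref{asm:state}. There are $T_0>0$ and $C_1$ such that
\begin{equation}\label{eq:coer}
\|h(t)\|_{\cV}\le C_1\|\cL_{\rho_1(t)}h(t)\|_-\quad\text{for almost every }t\in[0,T_0]
\end{equation}
in each of the following cases.
\begin{enumerate}
\item[(a)] Assumption~\ref{asm:tail} holds and $\rho_1(0)>0$ on $\Omega$. Here $T_0,C_1$ depend only on $\rho_1,B,C_0$, and $T_0=T$ is allowed if $\rho_1>0$ on $[0,T]\times\Omega$.
\item[(b)] $\rho_1(0)>0$ almost everywhere, and $\|h(t)-t^kg\|_{\cV}=o(t^k)$ as $t\downarrow0$ for some $k\ge0$ and some nonconstant $g\in\cV\cap H^1_{\rm loc}$.
\end{enumerate}
\end{proposition}

\subsection{Stability and the Runge--Gross theorem}

For a difference $\eps$ of densities, define
\[ \delta_\eps(t)=\|\eps(t)\|_{W^{2,3/2}}+\|\dot\eps(t)\|_{L^1\cap L^3}+\|\ddot\eps(t)\|_- . \]

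\begin{theorem}\label{thm:stab}
Let two systems satisfy Assumptions~\ref{asm:pot}--\ref{asm:state} and \eqref{eq:coer}, and put $\eps=\rho_2-\rho_1$. Then, for almost every $t\le T_0$,
\begin{multline*}
\|h(t)\|_{\cV}+\min_{\theta\in\R}\|e^{i\theta}\psi_2(t)-\psi_1(t)\|_{H^1}\\
\le C\big\{\|\psi_2(0)-\psi_1(0)\|_{H^1}+\delta_\eps(t)+\|\delta_\eps\|_{L^2(0,t)}\big\}.
\end{multline*}
The constant depends only on $N,T,C_1$ and the bounds in the two assumptions.
\end{theorem}

Two spatial derivatives of the density are to be expected, since a one-particle ground state has $v=\Delta\sqrt\rho/\sqrt\rho$ up to a constant. Setting $\eps=0$ gives the main result.

\begin{theorem}[Runge--Gross theorem]\label{thm:RG}
Let two systems satisfy Assumptions~\ref{asm:pot}--\ref{asm:state}, with the same initial state and the same density $\rho$ on $[0,T]$.
\begin{enumerate}
\item[(i)] Suppose $\Omega=\T^3$, or $\Omega=\R^3$ and Assumption~\ref{asm:tail} holds. If $\rho>0$ on $[0,T]\times\Omega$, then $V_2-V_1$ depends only on time, and the states agree up to a phase. If only $\rho(0)>0$ on $\Omega$, the same holds on an initial time interval.
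\item[(ii)] Suppose $\rho(0)>0$ almost everywhere and $V_2-V_1=E(t)\cdot x+w(t)$, where $(E,w)$ is real analytic from $[0,T]$ into $\R^3\times W^{1,\infty}$. Then $V_2-V_1$ depends only on time.
\end{enumerate}
\end{theorem}

Part (ii) asks for analyticity of the difference alone. The states, the density and the common part of the potentials need not have Taylor expansions.

\subsection{Estimation error and existence of the Kohn--Sham potential}

\begin{assumption}\label{asm:KS}
The function $\rho\in C^\infty([0,T]\times\T^3)$ has constant spatial integral. The orbitals $\Phi_0\in C^\infty(\T^3;\mathbb{C}^m)$ satisfy $|\Phi_0|^2=\rho(0)>0$ and $-2\Div\Im(\bar\Phi_0\cdot\nabla\Phi_0)=\dot\rho(0)$.
\end{assumption}

Apart from smoothness and positivity, these conditions are necessary, by the continuity equation.

\begin{theorem}\label{thm:KS}
Let Assumption~\ref{asm:KS} hold and $\|\rho\|_{C^7}\le M$. There is $T_*\in(0,T]$, depending only on $T$, $M$, $\|\Phi_0\|_{H^4}$ and $\min\rho(0)$, with the following properties.
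\begin{enumerate}
\item[(i)] There is a unique smooth real $v$ on $[0,T_*]\times\T^3$ with spatial mean zero such that the solution of $i\dot\Phi=(-\Delta+v)\Phi$, $\Phi(0)=\Phi_0$, has $|\Phi|^2=\rho$.
\item[(ii)] Let $\tilde\rho$ satisfy the same hypotheses, with the same $\Phi_0$ and $M$. For $0<\lambda\le1$, system \eqref{eq:ridge} with input $\tilde\rho$ has a smooth solution on $[0,T_*]$, and
\[ \sup_{t\le T_*}\|\hat v_\lambda(t)-v(t)\|_{L^{3/2}}\le C\Big\{\lambda+\sup_{t\le T_*}\delta_{\tilde\rho-\rho}(t)\Big\}, \]
where $C$ does not depend on $\lambda$ or $\tilde\rho$.
\end{enumerate}
\end{theorem}

Thus the regularization bias is $O(\lambda)$, and the sensitivity to errors in the density stays bounded as $\lambda\to0$.

\section{Applications to Coulomb Systems}\label{sec:app}

\begin{corollary}\label{cor:mol}
Let $\Omega=\R^3$ and $u=|x|^{-1}$.
\begin{enumerate}
\item[(i)] Fix $\psi(0)\in H^2$. Consider all potentials
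\[ V(t,x)=-\sum_l\frac{Z_l}{|x-R_l(t)|}+\int\frac{\sigma(t,y)}{|x-y|}\,dy+E(t)\cdot x \]
with finitely many Lipschitz paths $R_l$, bounded measurable $E$, and compactly supported $\sigma$ that is Lipschitz in time into $L^\infty$. A density that is positive on $[0,T]\times\R^3$ arises from at most one such $V$.
\item[(ii)] Let $\psi(0)$ be any eigenstate of a molecule with fixed point nuclei. Consider perturbations $E(t)\cdot x+w(t)$ with $(E,w)$ real analytic from $[0,T]$ into $\R^3\times W^{1,\infty}$. Two of them that produce the same density differ by a function of time.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:KS}
Let $\Omega=\T^3$ and let $u$ be the periodic Coulomb potential. Let $v$ be smooth, with $\partial_t^kv(0)=0$ for all $k\ge1$, and let $\psi(0)$ be a normalized eigenstate of $H(0)$ with positive density. Then there are $N$ smooth orthonormal orbitals satisfying Assumption~\ref{asm:KS} for the interacting density. For every such choice, a unique smooth mean-zero Kohn--Sham potential reproduces that density on an initial time interval.
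\end{corollary}

A potential in Corollary~\ref{cor:KS} is analytic in time only if it is static.

\appendix
\section*{Supplementary Material}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{S.\arabic{subsection}}

\subsection{Preliminary bounds}

The Sobolev inequalities for Hilbert-valued functions of $x_j$ give
\begin{equation}\label{eq:sob}
[\psi]_p\lesssim\|\psi\|_{H^1}\quad(2\le p\le6),\qquad[\psi]_\infty\lesssim\|\psi\|_{H^2}.
\end{equation}
The embedding $H^1(\Omega)\subset L^{6,2}$, H\"older's inequality in Lorentz spaces and Hardy's inequality, each applied in one particle variable, give
\begin{equation}\label{eq:mult}
\begin{gathered}
\|g^\sharp\psi\|\lesssim\|g\|_{L^{3,\infty}+L^\infty}\|\psi\|_{H^1},\qquad\|U\psi\|\lesssim\|\psi\|_{H^1},\\
|\langle\phi,g^\sharp\psi\rangle|\lesssim\|g\|_{L^{3/2,\infty}+L^\infty}\|\phi\|_{H^1}\|\psi\|_{H^1}.
\end{gathered}
\end{equation}
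Under Assumption~\ref{asm:pot}, $H(t)$ is therefore self-adjoint on $H^2$, and its quadratic form on $H^1$ is Lipschitz in $t$. For a large constant $K$,
\begin{equation}\label{eq:graph}
\|\psi\|_{H^2}\lesssim\|H(t)\psi\|+\|\psi\|,\qquad\langle\psi,(H(t)+K)\psi\rangle\asymp\|\psi\|_{H^1}^2 .
\end{equation}

Under Assumption~\ref{asm:state}, the product rule and \eqref{eq:sob} show that $\rho(t)$ is bounded in $W^{2,1}\cap H^2$, hence in $W^{1,p}$ for $1\le p\le6$. It is also Lipschitz into $L^1$. By Rellich's theorem, $t\mapsto\rho(t)$ is continuous for locally uniform convergence and in $W^{1,3}_{\rm loc}$.

\subsection{Proof of Proposition~\ref{prop:regular}}

Uniqueness follows from conservation of the $L^2$ norm. For existence we use Kato's theorem \citep[Theorem X.70]{RS} in the following form. If the $H(t)$ are self-adjoint on $H^2$ and depend in a $C^1$ way on $t$ as operators $H^2\to L^2$, there is a unitary propagator $\mathcal{U}(t,s)$, and data in $H^2$ give solutions in $C_tH^2\cap C^1_tL^2$.

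We apply this to approximate problems and prove the bounds of Assumption~\ref{asm:state} uniformly. The approximate potentials converge in $L^2_{\rm loc}$, so a weak limit of the solutions solves \eqref{eq:model} and inherits the bounds.

\emph{The whole space.} Truncate $u$, mollify $v$ in space and time, and mollify $A$. The bounds on $|u|$, $v$ and $A$ in Assumption~\ref{asm:pot} hold uniformly. The function $Y=U+v^\sharp$ is now bounded. We use two known results.
\begin{itemize}
\item On $\R^3$, $\|e^{it\Delta}g\|_{L^2_tL^{6,2}}+\|e^{it\Delta}g\|_{L^{8/3}_tL^4}\lesssim\|g\|$ \citep[Theorems 1.2 and 10.1]{KT}.
\item An integral operator bounded from Banach-valued $L^p_t$ to $L^q_t$, with $p<q$, remains bounded when the integration is restricted to $s<t$ \citep{CK}.
\end{itemize}
The propagator $S(t,s)$ of $-\sum_jD_j^2$ is the free propagator followed by a translation and a phase. Hence, on $[0,T]$,
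\begin{equation}\label{eq:str}
\|YS(\cdot,s)g\|_{L^2_tL^2}+\|[S(\cdot,s)g]_6\|_{L^2_t}+\|[S(\cdot,s)g]_4\|_{L^{8/3}_t}\lesssim\|g\| .
\end{equation}
To see this, apply the three-dimensional estimate in $x_j$, or in $(x_j-x_k)/\sqrt2$ for an interaction term. The evolution in the other variables is unitary. An orthonormal expansion in those variables and Minkowski's inequality give \eqref{eq:str}.

On an interval $I=[t_0,t_0+\ell]$ with $\ell\le1$, put
\[ Z(\xi)=\|\xi\|_{L^\infty(I;L^2)}+\|Y\xi\|_{L^2(I;L^2)}+\|[\xi]_6\|_{L^2(I)} . \]
For $\xi=\int_{t_0}^tS(t,s)G(s)\,ds$, Minkowski's inequality and \eqref{eq:str} give $Z(\xi)\lesssim\|G\|_{L^1_tL^2}$. The dual of the last bound in \eqref{eq:str} and the Christ--Kiselev lemma give $Z(\xi)\lesssim\|G\|_{L^{8/5}_tL^{4/3}_{x_j}L^2}$ for each $j$.

The function $\xi=\dot\psi$ solves $i\dot\xi=-\sum_jD_j^2\xi+Y\xi+\dot H\psi$ in $H^{-2}$. Its norm $Z(\xi)$ is finite because the approximate potentials are bounded. Cutting $\dot v$ at a fixed height gives $\dot v=g_1+g_2$, with $g_1$ uniformly bounded in $L^{4/3}$ and $g_2$ in $L^\infty$. By \eqref{eq:sob}, $g_1(x_j)\psi$ has $L^{4/3}_{x_j}L^2$ norm $\lesssim\|\psi\|_{H^2}$. The remaining terms of $\dot H\psi$ have $L^2$ norm $\lesssim\|\psi\|_{H^2}$. With \eqref{eq:graph}, Duhamel's formula yields
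\[ Z(\dot\psi)\lesssim\|\dot\psi(t_0)\|+\ell^{1/2}\{Z(\dot\psi)+\|\psi(0)\|\}. \]
For a fixed small $\ell$, the term $Z(\dot\psi)$ on the right is absorbed. Finitely many intervals cover $[0,T]$, which gives the required bounds.

\emph{The torus.} Keep $u$ and $v(0)$, and mollify $\dot v$. The identity $\frac{d}{dt}\langle\psi,H\psi\rangle=\langle\psi,\dot v^\sharp\psi\rangle$, together with \eqref{eq:mult} and \eqref{eq:graph}, shows that $\mathcal{U}(t,s)$ is uniformly bounded on $H^1$. Moreover,
\[ \dot\psi(t)=-i\,\mathcal{U}(t,0)H(0)\psi(0)-i\int_0^t\mathcal{U}(t,s)\dot v^\sharp\psi(s)\,ds . \]
By \eqref{eq:sob} and \eqref{eq:graph}, $\|\dot v^\sharp\psi\|_{H^1}\lesssim\|\dot v\|_{H^1}\|\psi\|_{H^2}\lesssim\|\dot\psi\|+\|\psi\|$. Gronwall's inequality bounds $\dot\psi$ in $H^1$, and hence bounds $[\dot\psi]_6$ and $\|\psi\|_{H^2}$. \qed

\subsection{Proof of Proposition~\ref{prop:force}}

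Let $X=2\nabla f^\sharp\cdot D+\Delta f^\sharp$, where $D=(D_1,\dots,D_N)$. The operator $-iX=i[H,f^\sharp]$ is symmetric, and $\frac d{dt}\int f\rho=\langle\psi,-iX\psi\rangle$. This function of time is Lipschitz. Wherever $\psi$ and $A$ are differentiable and \eqref{eq:model} holds,
\[ \frac{d^2}{dt^2}\int f\rho=2\Re\langle H\psi,X\psi\rangle+2\int\rho\,\dot A\cdot\nabla f . \]
For smooth compactly supported $\psi$, integration by parts gives
\begin{align*}
2\Re\langle-D^2\psi,X\psi\rangle&=4\sum_j\langle D_j\psi,\operatorname{Hess}f(x_j)D_j\psi\rangle-\int\rho\,\Delta^2f,\\
2\Re\langle(U+v^\sharp)\psi,X\psi\rangle&=2\int(U+v^\sharp)\Div(|\psi|^2\nabla f^\sharp)\\
&=-2\int|\psi|^2\nabla f^\sharp\cdot\nabla U+2\int v\Div(\rho\nabla f).
\end{align*}
The outer expressions are continuous on $H^2$, so the identities extend to $H^2$. Since $2\int\rho\,\dot A\cdot\nabla f=-2\int(\dot A\cdot x)\Div(\rho\nabla f)$, this proves \eqref{eq:reg}.

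Put $\phi=\psi_2-\psi_1$ and $\chi=(\psi_1+\psi_2)/2$. The two vectors $D_j\psi$ differ in $L^2$ by $\lesssim\|\phi\|_{H^1}+|A_2-A_1|$. For either system,
\[ \|\operatorname{Hess}f(x_j)D_j\psi\|\le\|\operatorname{Hess}f\|_{L^3}[D_j\psi]_6\lesssim\|f\|_{W^{2,3}} . \]
This bounds the difference of the kinetic terms.

For the interaction, put $\omega=1+|x_j-x_k|^{-1}$ with $j\ne k$, and note that $|\psi_2|^2-|\psi_1|^2=2\Re(\bar\phi\cdot\chi)$. Hardy's inequality in $x_k$, followed by \eqref{eq:sob} in $x_j$, gives
\begin{align*}
\int|\nabla f(x_j)|\,\omega^2|\phi||\chi|&\lesssim\|\phi\|_{H^1}\big\||\nabla f(x_j)|\,(|\chi|+|\nabla_k\chi|)\big\|\\
&\lesssim\|\phi\|_{H^1}\|\nabla f\|_{L^3}\|\chi\|_{H^2}.
\end{align*}
Summation over $j\ne k$ completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:coer}}

\begin{lemma}\label{lem:liou}
Let $\rho\in W^{1,1}\cap H^2$ be positive almost everywhere. If $g\in\cV\cap H^1_{\rm loc}$ and $\cL_\rho g=0$, then $g$ is constant.
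\end{lemma}

\begin{proof}
We have $\int\rho\nabla g\cdot\nabla f=0$ for every compactly supported $f\in H^1$. Let $\Gamma(s)=(1+s^2)^{1/2}$ and take $f=\zeta\,\Gamma'(g)$ with a smooth cutoff $\zeta\ge0$. Then
\[ \int\zeta\rho\,\Gamma''(g)|\nabla g|^2=\int\Gamma(g)\Div(\rho\nabla\zeta). \]
On the torus take $\zeta=1$. On $\R^3$ take $\zeta=\zeta_0(x/L)$, with $\zeta_0=1$ on the unit ball. We have $\Gamma(g)\lesssim1+|x|+|g_1|$ for some $g_1\in L^{3/2}$. For $L\ge1$, the right side is thus bounded by a multiple of
\[ \int_{|x|\ge L}(1+|g_1|)(\rho+|\nabla\rho|). \]
This tends to zero as $L\to\infty$, because $\rho$ and $\nabla\rho$ lie in $L^1\cap L^3$. Hence $\nabla g=0$ almost everywhere.
\end{proof}

\emph{Case (a).} Suppose $\rho_*=\rho_1(t_*)$ is positive on $\Omega$. We claim that $\|g\|_{\cV}\lesssim\|\cL_{\rho_1(t)}g\|_-$ for all $t$ near $t_*$ and all $g$ with $\|g\|_{\cV}\le C_0\|g\|_B$. Case (a) then follows by taking $t_*=0$, or by compactness of $[0,T]$.

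If the claim fails, there are $t_l\to t_*$ and $g_l$ such that, with $r_l=\rho_1(t_l)$,
\[ \|g_l\|_{\cV}=1,\qquad\|g_l\|_B\ge1/C_0,\qquad\|\cL_{r_l}g_l\|_-\to0 . \]
Subtract constants and pass to a subsequence, so that $g_l$ converges weakly in $L^{3/2}_{\rm loc}$ to some $g\in\cV$. Since $r_l\to\rho_*$ in $W^{1,3}_{\rm loc}$, we have $\cL_{\rho_*}g=0$.

We first show that $g$ is not constant. The functions $y_l=r_lg_l$ satisfy
\[ \Delta y_l=\Div(g_l\nabla r_l)-\tfrac12\cL_{r_l}g_l , \]
and $g_l\nabla r_l$ is bounded in $L^{6/5}_{\rm loc}$. For a cutoff $\zeta$, the sequence $(1-\Delta)(\zeta y_l)$ is therefore the sum of a null sequence in $W^{-2,3/2}$ and a bounded sequence in $W^{-1,6/5}$. So $\zeta y_l$ is the sum of a null sequence in $L^{3/2}$ and a bounded sequence in $W^{1,6/5}$. By Rellich's theorem, $y_l$ is precompact in $L^{3/2}(B)$. As $r_l\to\rho_*>0$ uniformly on $\bar B$, we get $g_l\to g$ in $L^{3/2}(B)$. Thus $\|g\|_B\ge1/C_0$.

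Next, $y=\rho_*g$ solves $\Delta y=\Div(y\nabla\rho_*/\rho_*)$, where $\nabla\rho_*/\rho_*\in L^6_{\rm loc}$. Starting from $y\in L^{3/2}_{\rm loc}$, interior regularity for the Laplacian gives in turn
\[ y\in W^{1,6/5}_{\rm loc}\subset L^2_{\rm loc},\qquad y\in W^{1,3/2}_{\rm loc}\subset L^3_{\rm loc},\qquad y\in H^1_{\rm loc}. \]
Hence $g\in H^1_{\rm loc}$. By Lemma~\ref{lem:liou} it is constant, a contradiction.

\emph{Case (b).} By Lemma~\ref{lem:liou}, there is $f\in C_c^\infty$ with $\langle\cL_{\rho_1(0)}g,f\rangle\ne0$. Continuity of $\rho_1$ in $W^{1,3}_{\rm loc}$ shows that $t^{-k}\langle\cL_{\rho_1(t)}h(t),f\rangle$ converges to this number. For small $t$, therefore, $\|h(t)\|_{\cV}\lesssim t^k\lesssim\|\cL_{\rho_1(t)}h(t)\|_-$. \qed

\subsection{Proofs of Theorems~\ref{thm:stab} and \ref{thm:RG}}

Put $w=v_2-v_1$ and $\alpha=A_2-A_1$. Let $c(t)$ be the average of $w(t)$ over the unit ball, or over the torus. It is bounded and Lipschitz. Replace $v_2$ by $v_2-c$ and $\psi_2$ by $\exp(iN\int_0^tc)\psi_2$. This preserves the assumptions, the density and the initial state, and it makes $\|h\|_{\cV}\asymp\|w\|_*+|\dot\alpha|$.

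Write $\phi=\psi_2-\psi_1$, $\chi=(\psi_1+\psi_2)/2$, $\bar H=(H_1+H_2)/2$ and $\delta=\delta_\eps$. By \eqref{eq:graph}, the relative energy
\[ \cE=\langle\phi,(\bar H+K)\phi\rangle+|\alpha|^2 \]
satisfies $\cE\asymp\|\phi\|_{H^1}^2+|\alpha|^2$.

\emph{Step 1: the energy controls the potential.} Subtracting the two equations \eqref{eq:reg} gives
\[ \cL_{\rho_1}h=\cD_2(\psi_2)-\cD_1(\psi_1)-\ddot\eps-\Delta^2\eps-\cL_\eps V_2 . \]
The Sobolev and H\"older inequalities give
\[ \|\Div(\eps\nabla f)\|_{L^1\cap L^2}+\|\eps\nabla f\|_{L^1}\lesssim\|\eps\|_{W^{2,3/2}}\|f\|_{W^{2,3}} . \]
Since $v_2$ is bounded in $L^2+L^\infty$ and $\dot A_2$ is bounded, $\|\cL_\eps V_2\|_-\lesssim\delta$. Also $\|\ddot\eps+\Delta^2\eps\|_-\lesssim\delta$. Proposition~\ref{prop:force} and \eqref{eq:coer} now yield
\begin{equation}\label{eq:step1}
\|w\|_*+|\dot\alpha|\lesssim\cE^{1/2}+\delta .
\end{equation}

\emph{Step 2: the cancellation.} The difference of the states solves
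\begin{equation}\label{eq:diff}
i\dot\phi=\bar H\phi+w^\sharp\chi+G\chi,\qquad G=-2i\alpha\cdot\sum_j\nabla_j+N(|A_2|^2-|A_1|^2).
\end{equation}
For two times $t,t'$, the increment of $\langle\phi,\bar H\phi\rangle$ equals
\[ \langle\phi(t'),\{\bar H(t')-\bar H(t)\}\phi(t')\rangle+\Re\langle\phi(t')-\phi(t),\bar H(t)\{\phi(t')+\phi(t)\}\rangle . \]
The map $\phi$ is Lipschitz into $L^2$, continuous into $H^1$ and weakly continuous into $H^2$. Hence $\cE$ is Lipschitz, and almost everywhere
\[ \frac d{dt}\langle\phi,\bar H\phi\rangle\le C\|\phi\|_{H^1}^2+2\Re\langle\dot\phi,\bar H\phi\rangle . \]
By \eqref{eq:diff} and $\Re\langle\dot\phi,i\dot\phi\rangle=0$, the last term is $-2\Re\langle\dot\phi,w^\sharp\chi+G\chi\rangle$. On the other hand, $\eps=2\sum_jM_j\Re(\bar\phi\cdot\chi)$, so that
\[ \int w\dot\eps=2\Re\langle\dot\phi,w^\sharp\chi\rangle+2\Re\langle w^\sharp\phi,\dot\chi\rangle . \]
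These integrals converge absolutely by \eqref{eq:mult}. Combining the two formulas,
\begin{equation}\label{eq:key}
2\Re\langle\dot\phi,\bar H\phi\rangle=-\int w\dot\eps+2\Re\langle w^\sharp\phi,\dot\chi\rangle-2\Re\langle\dot\phi,G\chi\rangle .
\end{equation}

\emph{Step 3: closing the estimate.} Put $b=1+[\dot\chi]_6$, which lies in $L^2(0,T)$. H\"older's inequality, with exponents $(3/2,3)$ and $(3/2,6,6)$ for the $L^{3/2}$ part of $w$, gives
\[ \Big|\int w\dot\eps\Big|\lesssim\|w\|_*\delta,\qquad|\langle w^\sharp\phi,\dot\chi\rangle|\lesssim b\,\|w\|_*\|\phi\|_{H^1}. \]
We have $\|G\chi\|_{H^1}\lesssim|\alpha|$, and $\|w^\sharp\chi\|_{H^{-1}}\lesssim\|w\|_*$ by \eqref{eq:mult}. Thus \eqref{eq:diff} gives $\|\dot\phi\|_{H^{-1}}\lesssim\cE^{1/2}+\|w\|_*$, and so
\[ |\langle\dot\phi,G\chi\rangle|+\Big|\frac d{dt}\|\phi\|^2\Big|+\Big|\frac d{dt}|\alpha|^2\Big|\lesssim\cE^{1/2}(\cE^{1/2}+\|w\|_*+|\dot\alpha|). \]
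Inserting \eqref{eq:step1} in these bounds, we obtain
\[ \dot\cE\le C(\cE^{1/2}+\delta)(b\,\cE^{1/2}+\delta)\le C'(b^2\cE+\delta^2). \]
Gronwall's inequality gives $\cE(t)\lesssim\cE(0)+\int_0^t\delta^2$. Together with \eqref{eq:step1} and $\alpha(0)=0$, this proves Theorem~\ref{thm:stab}.

Theorem~\ref{thm:RG}(i) follows from Theorem~\ref{thm:stab} and Proposition~\ref{prop:coer}(a). For (ii), suppose some Taylor coefficient of $h$ at $t=0$ is nonconstant in $x$. The first such coefficient satisfies Proposition~\ref{prop:coer}(b). Theorem~\ref{thm:stab} then gives $\|h(t)\|_{\cV}=0$ for small $t$, a contradiction. Hence all coefficients are constant in $x$, and analyticity extends the conclusion to $[0,T]$. \qed

\subsection{Proof of Theorem~\ref{thm:KS}}

We use the standard Moser inequality
\begin{equation}\label{eq:moser}
\|\partial^\beta f\,\partial^\gamma g\|\lesssim\|f\|_{L^\infty}\|g\|_{H^s}+\|f\|_{H^s}\|g\|_{L^\infty},\qquad|\beta|+|\gamma|\le s .
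\end{equation}
In Steps 1--3, $(\Phi,v)$ denotes the solution of \eqref{eq:ridge} with input $\rho$, and $\eps=|\Phi|^2-\rho$.

\emph{Step 1: fixed $\lambda$.} The function $\cD(\Phi)-F$ has mean zero. By the Lax--Milgram lemma and regularity for $\Delta^2$, the second equation of \eqref{eq:ridge} defines a locally Lipschitz map $\Phi\mapsto v$ from $H^{s+1}$ to $H^{s+2}$ for each integer $s\ge3$. Picard iteration gives a solution in $H^{s+1}$, which continues as long as that norm is bounded. Assumption~\ref{asm:KS} gives $\eps(0)=\dot\eps(0)=0$, and $\eps$ has mean zero.

Let $\kappa=\min\rho(0)/2$. Consider an interval $[0,T']$ on which
\begin{equation}\label{eq:boot}
r\ge\kappa,\qquad\|\Phi\|_{H^4}\le R,
\end{equation}
where $R$ will be chosen below. The constants $C_s$ may depend on $\kappa$, $R$ and $\rho$, but not on $\lambda$. For $s\le5$ they depend on $\rho$ only through $M$.

\emph{Step 2: an elliptic bound.} We claim that, for every $s\ge1$,
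\begin{equation}\label{eq:tame}
\|v\|_{H^s}\le C_s(1+\|\Phi\|_{H^{s+1}}).
\end{equation}
Apply $\partial^\beta$, $|\beta|\le s-1$, to the elliptic equation and test with $\partial^\beta v$. The term containing $\lambda$ is nonnegative, so
\[ \kappa\|\nabla\partial^\beta v\|\lesssim\|\cD(\Phi)-F\|_{H^{s-2}}+\|[\partial^\beta,r]\nabla v\| . \]
By \eqref{eq:moser}, the first term is at most $C_s(1+\|\Phi\|_{H^{s+1}})$. The commutator vanishes for $s=1$. For $s=2,3$ it is at most $C\|v\|_{H^{s-1}}$, since $r$ is bounded in $H^4\subset C^2$. This proves \eqref{eq:tame} for $s\le3$, and so bounds $v$ in $W^{1,\infty}$. For larger $s$, \eqref{eq:moser} bounds the commutator by $C_s(\|v\|_{H^{s-1}}+\|r\|_{H^{s-1}})$, and \eqref{eq:tame} follows by induction.

For fixed $\lambda$, the elliptic equation and \eqref{eq:tame} also give $\|v\|_{H^{s+1}}\le C_{s,\lambda}(1+\|\Phi\|_{H^{s+1}})$. By Duhamel's formula and Gronwall's inequality, no Sobolev norm of $\Phi$ blows up while \eqref{eq:boot} holds. The solution is therefore smooth on $[0,T']$.

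\emph{Step 3: an energy bound uniform in $\lambda$.} Let $s\ge3$, $|\beta|\le s$ and $J=\Im(\bar\Phi\cdot\nabla\Phi)$, so that $\dot r=-2\Div J$. Define
\[ R_1=\nabla\partial^\beta(v\Phi)-\Phi\nabla\partial^\beta v,\qquad R_2=\Div\{\partial^\beta J-\Im(\bar\Phi\cdot\nabla\partial^\beta\Phi)\}. \]
Then
\begin{align*}
\frac d{dt}\|\nabla\partial^\beta\Phi\|^2&=-2\int\nabla\partial^\beta v\cdot\Im(\bar\Phi\cdot\nabla\partial^\beta\Phi)+2\Im\langle\nabla\partial^\beta\Phi,R_1\rangle\\
&=-\int\partial^\beta v\,\partial^\beta\dot r-2\int R_2\,\partial^\beta v+2\Im\langle\nabla\partial^\beta\Phi,R_1\rangle .
\end{align*}
The terms of $R_1$ are products of derivatives of $v$ and $\nabla\Phi$ of total order at most $s$. Those of $R_2$ are such products of $\nabla\bar\Phi$ and $\nabla\Phi$. By \eqref{eq:moser} and \eqref{eq:tame}, $\|R_1\|+\|R_2\|\le C_s(1+\|\Phi\|_{H^{s+1}})$.

Since $r=\rho+\eps$, equation \eqref{eq:resid} gives
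\[ \int\partial^\beta v\,\partial^\beta\dot r=\int\partial^\beta v\,\partial^\beta\dot\rho+\frac1{2\lambda}\frac d{dt}Q(\partial^\beta\eps). \]
The first term on the right is controlled by \eqref{eq:tame}. Consequently
\[ \cE_s=\|\Phi\|^2+\sum_{|\beta|\le s}\Big\{\|\nabla\partial^\beta\Phi\|^2+\frac{Q(\partial^\beta\eps)}{2\lambda}\Big\}\quad\text{satisfies}\quad\dot\cE_s\le C_s(1+\cE_s). \]
The terms $Q$ vanish at $t=0$, so $\cE_s(0)$ does not depend on $\lambda$.

Choose $R$ so that $\cE_3\le\cE_3(0)+1$ implies $\|\Phi\|_{H^4}\le R/2$. Under \eqref{eq:boot} we also have $\|\dot r\|_{L^\infty}\lesssim R^2$. A continuity argument now gives $T_*$, with the stated dependence, such that \eqref{eq:boot} holds on $[0,T_*]$ for all $\lambda$. On this interval, $\Phi$ and $v$ are bounded in every $H^s$, uniformly in $\lambda$. Differentiating the elliptic equation in time and testing with $\dot v$ bounds $\dot v$ uniformly in $H^1$.

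Finally, \eqref{eq:resid} gives
\[ \eps(t)=\lambda\int_0^t\sin\{(t-t')\Delta\}\,\Delta v(t')\,dt' . \]
Hence $\|\eps\|_{H^2}+\|\dot\eps\|_{H^1}+\|\ddot\eps\|_{H^{-2}}\lesssim\lambda\sup_t\|v\|_{H^5}$, and
\begin{equation}\label{eq:bias}
\sup_{t\le T_*}\delta_\eps(t)\lesssim\lambda .
\end{equation}

\emph{Step 4: the limit.} By the Arzel\`a--Ascoli theorem, the solutions converge in $C_tH^s$, for all $s$, along a sequence $\lambda\to0$. The limit $(\Phi,v)$ solves the Schr\"odinger equation, with $|\Phi|^2=\rho\ge\kappa$ and $\cL_\rho v=\cD(\Phi)-F$. Using these two equations alternately gives smoothness in time. Uniqueness is Theorem~\ref{thm:RG}(i) with $N=1$. This proves (i).

For (ii), apply Steps 1--3 to $\tilde\rho$. The resulting systems satisfy Assumptions~\ref{asm:pot}--\ref{asm:state} and \eqref{eq:bias}, uniformly in $\lambda$ and $\tilde\rho$. Use Theorem~\ref{thm:stab} and Proposition~\ref{prop:coer}(a), with the solution from (i) as system 1 and the regularized solution as system 2. Their densities differ by $(r-\tilde\rho)+(\tilde\rho-\rho)$, and the bound follows. \qed

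\subsection{Proofs of the corollaries}

In Corollary~\ref{cor:mol}, take $A=-\int_0^tE$. Assumption~\ref{asm:pot} holds, and Proposition~\ref{prop:regular} gives Assumption~\ref{asm:state}. In (i), the difference of two potentials is harmonic outside a ball. By Example~\ref{ex:tail} and Theorem~\ref{thm:RG}(i) it is constant in $x$, and its form at infinity makes it zero. In (ii), the eigenstate is real analytic off the collision set, whose complement is connected and has full measure. It is therefore nonzero almost everywhere, and so is $\rho(0)$. Theorem~\ref{thm:RG}(ii) applies.

For Corollary~\ref{cor:KS}, we first show that $\rho$ is smooth. As in \citet{FHHS}, we translate all particles together, which leaves $U$ unchanged. Let $P=\sum_j\nabla_j$, $\psi_0=\psi(0)$ and $H(0)\psi_0=\mu\psi_0$. The commutator $[P,H(0)]=(\nabla v(0))^\sharp$ is smooth and bounded. Difference quotients and \eqref{eq:graph} then give $P^\beta\psi_0\in H^2$ for all $\beta$, by induction.

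Extend $v$ by $v(0)$ to negative times, where $\psi(t)=e^{-i\mu t}\psi_0$, and extend it smoothly beyond $T$. For $|\tau|<1$, the function $\psi(t+\tau,x_1+y,\dots,x_N+y)$ solves \eqref{eq:model} with potential $v(t+\tau,\cdot+y)$. Its value at $t=-1$ is smooth in $(\tau,y)$ as an element of $L^2$. The potential is a bounded perturbation of $-\Delta+U$ and is smooth in $(\tau,y)$ in the supremum norm. By the Dyson series, the translated solution is smooth in $(\tau,y)$ into $L^2$ at each $t$. Thus $\rho(t+\tau,\cdot+y)$ is smooth into $L^1$, and $\rho$ is smooth by Sobolev embedding. Since $\rho$ is constant for $t\le0$, we have $\dot\rho(0)=0$.

For the orbitals we use the construction of \citet{Har}. Write $x=(z,x')\in\T\times\T^2$ and
\[ \vartheta(x)=\frac{\int_0^z\rho(0,s,x')\,ds}{\int_0^1\rho(0,s,x')\,ds},\qquad\varphi_k=\{\rho(0)/N\}^{1/2}e^{2\pi ik\vartheta}, \]
where $k$ runs over a set of $N$ integers symmetric about zero. These functions are smooth and periodic, and the substitution $z\mapsto\vartheta$ shows that they are orthonormal. Their total density is $\rho(0)$ and their total current is zero. So Assumption~\ref{asm:KS} holds, and Theorem~\ref{thm:KS} applies to this or any other admissible choice. The orbitals stay orthonormal because they evolve under the same unitary propagator. \qed

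\end{document}
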